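\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Generic symplectic billiard tables \\ are determined by their area spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that a generic strictly convex planar domain, with sufficiently smooth boundary of positive curvature, is determined among all such domains by its area spectrum, up to area-preserving affine maps. No symmetry, closeness to an ellipse or deformation is assumed. The same holds for Mather's $\beta$-function. Among axially symmetric domains, area spectral rigidity holds on an open and dense set containing the ellipses.
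\end{abstract}

\section{Introduction}

The symplectic billiard of P. Albers and S. Tabachnikov \cite{AT} is played in a strictly convex planar domain $\Omega$ whose boundary has everywhere positive curvature. We call such a domain a \emph{table}. Three boundary points $x,y,z$ are consecutive on a trajectory when the chord $xz$ is parallel to the tangent at $y$. This rule defines a twist map generated by $\omega(x,y)=\det(x,y)$, and the action of a closed trajectory $\{x_j\}_{j=0}^q$ is $\sum_{j=0}^{q-1}\omega(x_j,x_{j+1})$.

Let $A$ be the area of $\Omega$. Following \cite{BBN}, the \emph{area spectrum} is the set
$$\mathcal A(\Omega)=\mathbb N\{\text{actions of closed trajectories}\}\cup\mathbb N\{A\}.$$
It records neither periods nor multiplicities. If $M(p,q)$ is the largest action with period $q$ and winding number $p$, Mather's $\beta$-function is given by $\beta(p/q)=-M(p,q)/q$. The \emph{marked area spectrum} is the sequence $\frac12M(1,q)$, $q\ge3$, of maximal areas of inscribed $q$-gons. We ask how much of the table these data determine.

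For Birkhoff billiards, J. De Simoi, V. Kaloshin and Q. Wei \cite{DS} showed that axially symmetric tables near a circle have no non-trivial symmetric isospectral deformations; see \cite{FKS} for tables with two axes near an ellipse. The symplectic counterpart is due to L. Baracco, O. Bernardi and A. Nardi \cite{BBN} and, independently, to C. Fierobe, A. Sorrentino and A. Vig \cite{FSV}: a sufficiently regular area-isospectral family of axially symmetric $C^7$ tables close to an ellipse is trivial. Far from ellipses, \cite{FSV} proves that symmetric isospectral families are tangent to a finite-dimensional space. Ellipses themselves are recognized by their $\beta$-function \cite{AT}, \cite{BBS}, and \cite{BBN} asks whether the marked area spectrum, or the $\beta$-function, determines a general table.

Generic results are known for some neighbouring problems. They concern the eigendata of periodic Birkhoff orbits \cite{HKS1}, finite-dimensional deformations of standard maps \cite{Hel}, and the dynamics of symplectic billiards \cite{BBG}.

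Our purpose is to remove, for generic tables, all three restrictions of \cite{BBN} and \cite{FSV}: the symmetry, the closeness to an ellipse, and the existence of a deformation.

\medskip
\noindent\textbf{DEFINITION.} Let $\mathcal D^r$ be the set of tables with $C^{r+1}$ boundary, with the $C^{r+1}$ topology of support functions. Let $\mathcal{AS}^r$ be the closed subset of axially symmetric tables. Both are Baire spaces. Two tables are \emph{equivalent} if an affine map of determinant $\pm1$ sends one to the other. A continuous family $(\Omega_\tau)_{|\tau|\le1}$ is
\begin{itemize}
\item \emph{area-isospectral} if $\mathcal A(\Omega_\tau)$ does not depend on $\tau$;
\item \emph{equi-affine} if each $\Omega_\tau$ is the image of $\Omega_0$ under an affine map of determinant $1$.
\end{itemize}
As in the normalizations of \cite{BBN} and \cite{FSV}, a family in $\mathcal{AS}^r$ comes with a continuously varying axis.

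\medskip
\noindent\textbf{THEOREM A.} Let $15\le r\le\infty$, and let $\mathcal X$ be either $\mathcal D^r$ or $\mathcal{AS}^r$. There is a residual set $\mathcal G\subset\mathcal X$ with the following property. Let $\Omega\in\mathcal G$, and let $\tilde\Omega$ be \emph{any} table in $\mathcal D^{15}$ such that
\begin{itemize}
\item[$(a)$] $\mathcal A(\tilde\Omega)=\mathcal A(\Omega)$, or
\item[$(b)$] the $\beta$-functions of $\Omega$ and $\tilde\Omega$ agree at $1/q$ and $2/q$ for all large $q$.
\end{itemize}
Then $\tilde\Omega$ is equivalent to $\Omega$. In particular, every continuous area-isospectral family in $\mathcal D^{15}$ through $\Omega$ is equi-affine.

\medskip
\noindent For symmetric deformations, the residual set can be replaced by an open one.

\medskip
\noindent\textbf{THEOREM B.} Let $15\le r\le\infty$. There is an open and dense set $\mathcal O\subset\mathcal{AS}^r$, containing all ellipses, such that every continuous area-isospectral family in $\mathcal{AS}^r$ with $\Omega_0\in\mathcal O$ is equi-affine.

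\medskip
\noindent Theorem A answers the question of \cite{BBN} on the $\beta$-function positively for generic tables. The question on the marked area spectrum, which sees only the rotation numbers $1/q$, has a negative answer in general.

\medskip
\noindent\textbf{THEOREM C.} Let $15\le r<\infty$. Every non-empty open subset of $\mathcal D^r$ contains two tables with the same marked area spectrum which are not affine images of each other.

\medskip
Theorem B contains the main theorem of \cite{BBN}, except that it asks for more derivatives ($r=15$ instead of $r=6$). We have not tried to optimize this number. We do not prove that \emph{every} table is rigid, and the set $\mathcal G$ is not explicit. Rigidity of all tables remains open, even near an ellipse if no symmetry is assumed.

Here is the idea. At leading order, the orbits of rotation number $1/q$ measure the modulus of the $q$-th Fourier coefficient of the affine curvature. Those of rotation number $2/q$ measure the same quantity, but with a different correction of relative size $1/q$, which couples high and low frequencies. We add to a table a tiny perturbation of very high frequency and show that every isospectral table must carry a similar one. The coupling then reveals the low frequencies of that table, and Baire's theorem concludes.

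Several ingredients are borrowed. The coordinates and expansions near the boundary go back to V.F. Lazutkin \cite{Laz} and to S. Marvizi and R. Melrose \cite{MM}, and in the affine setting to \cite{Lud}, \cite{BBN0}. Definition \ref{def:nonres} is a variant of the non-coincidence condition of \cite{MM}. The link between resonances and Fourier modes, and the comparison of several rotation numbers with the same denominator, appear in work on the Birkhoff conjecture \cite{ADK}, \cite{HKS2}. Section \ref{S4} combines the standard tools of truncated averaging, frequency splitting and the subharmonic Melnikov potential. Lemma \ref{lem:phase} is a variant of the classical recovery of a signal from its bispectrum. Symmetric orbits, Sard's theorem and M\"obius inversion enter Theorem B as in \cite{DS}, \cite{BBN}, \cite{FSV}.

Section \ref{S2} extracts the numbers $M(1,q)$ and $M(2,q)$ from the area spectrum. Section \ref{S3} rewrites the problem in terms of the affine curvature. Section \ref{S4} proves the asymptotic formula on which everything rests. The three theorems are proved in Sections \ref{S5}, \ref{S6} and \ref{S7}.

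\section{Preliminaries on the area spectrum}\label{S2}

All tables belong to $\mathcal D^{15}$. Let $H$ be the support function of $\Omega$ with respect to an interior point, $\rho=H+H''$ the radius of curvature, and $x(\varphi)$ the boundary point with outer normal $(\cos\varphi,\sin\varphi)$. The area, the mixed area of $\Omega$ and $-\Omega$, and the affine perimeter are
$$A=\frac12\int_0^{2\pi}H\rho\,d\varphi,\qquad V=\frac12\int_0^{2\pi}H(\varphi+\pi)\rho(\varphi)\,d\varphi,\qquad\lambda=\int_0^{2\pi}\rho^{2/3}d\varphi.$$
The difference body $\Omega-\Omega$ has area $2A+2V$. This is at least $4A$ by the Brunn--Minkowski inequality, and at most $6A$, with equality only for triangles \cite{RS}. Hence
\begin{equation}\label{AV}
A\le V<2A.
\end{equation}

For $0<2p<q$, a \emph{polygon of type $(p,q)$} is a sequence $x_j=x(\varphi_j)$ with $\varphi_{j+q}=\varphi_j+2\pi p$ and $\delta_j:=\varphi_{j+1}-\varphi_j\in[0,\pi]$. Put $\epsilon_j=\pi-\delta_j$. The polygon is a closed trajectory if, for all $j$, we have $0<\delta_j<\pi$ and
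\begin{equation}\label{law}
\int_{\varphi_{j-1}}^{\varphi_{j+1}}\rho(\varphi)\sin(\varphi-\varphi_j)\,d\varphi=0.
\end{equation}
We do not require $p$ and $q$ to be coprime, so multiples of actions are again actions.

\begin{lemma}
The action of a polygon of type $(p,q)$ equals each of the numbers
\begin{gather}
2pA-\sum_{j=0}^{q-1}\iint_{\varphi_j<v<u<\varphi_j+\delta_j}\rho(v)\rho(u)\sin(u-v)\,dv\,du,\label{act1}\\
(q-2p)V-\sum_{j=0}^{q-1}\iint_{\varphi_j-\epsilon_j<v<u<\varphi_j}\rho(v+\pi)\rho(u)\sin(u-v)\,dv\,du.\label{act2}
\end{gather}
\end{lemma}
\begin{proof}
Every $C^2$ function $S$ satisfies
$$S(\psi,\varphi)=\frac{S(\psi,\psi)+S(\varphi,\varphi)}2+\frac12\int_\psi^\varphi(\partial_2S-\partial_1S)(u,u)\,du-\iint_{\psi<v<u<\varphi}\partial_1\partial_2S(v,u)\,dv\,du.$$
The choice $S(v,u)=\omega(x(v),x(u))$ gives (\ref{act1}). For (\ref{act2}) take $S(v,u)=\omega(x(u),x(v+\pi))$, so that the action is $\sum S(\varphi_{j+1}-\pi,\varphi_j)$. The diagonal terms cancel, because $S(u,u)$ changes sign under $u\mapsto u+\pi$. The function $(\partial_2S-\partial_1S)(u,u)=H(u+\pi)\rho(u)+H(u)\rho(u+\pi)$ has period $\pi$ and integral $2V$ over a period. Finally, the intervals $[\varphi_{j+1}-\pi,\varphi_j]$ are adjacent modulo $\pi$ and have total length $(q-2p)\pi$.
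\end{proof}

The number $M(p,q)$ is the maximal action of a polygon of type $(p,q)$, and it is attained at a closed trajectory. We use this only for large $q$, with $p\le2$ or $q=2p+1$, where it is easy to check. The sum in (\ref{act1}), respectively (\ref{act2}), is $O(q^{-2})$ at a maximizer, so all its intervals are short. None is reduced to a point: otherwise we could move a common endpoint into an adjacent non-trivial interval and decrease the sum to first order.

Below, ``dimension'' means upper box dimension. We use Y. Yomdin's quantitative Sard theorem \cite{Yom}: \emph{the critical values of a real $C^n$ function on a closed disc of $\mathbb R^2$ form a set of dimension at most $2/n$.}

\begin{lemma}\label{lem:long}
The following hold, with constants locally uniform in $\Omega$.
\begin{itemize}
\item[$(a)$] For every $q_0$, the actions of closed trajectories of period at most $q_0$ form a compact set of dimension at most $2/15$. In particular, $\mathcal A(\Omega)$ has measure zero.
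\item[$(b)$] Closed trajectories of type $(p,q)$ with action below a fixed bound have action $2pA+O(q^{-2})$ or $(q-2p)V+O(q^{-2})$.
\item[$(c)$] For $p\in\{1,2\}$, the steps of a closed trajectory of type $(p,q)$ have affine length $p\lambda/q+O(q^{-3})$, and its action is
$$2pA-\frac{p^3\lambda^3}{6q^2}+O(q^{-4}).$$
\item[$(d)$] For $q=2p+1$ we have $M(p,q)=V-cq^{-2}+O(q^{-3})$, with $c>0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\eta_j=\min(\delta_j,\epsilon_j)$. The action of a closed trajectory is $\frac12\sum H(\varphi_j)|x_{j+1}-x_{j-1}|\ge c\sum\eta_j$. By (\ref{law}), $\delta_{j\pm1}=\delta_j(1+O(\delta_j))$ when $\delta_j$ is small. The same holds for $\epsilon_j$, since the integral in (\ref{law}) also vanishes on the complementary arc. If the action is bounded, so is $\prod(1+C\eta_j)$. Hence, if $\eta=\min_j\eta_j$ is small, then either all $\delta_j$ or all $\epsilon_j$ are $O(\eta)$. As $\eta=O(1/q)$, this proves $(b)$.

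Since $\sum\delta_j$ and $\sum\epsilon_j$ are at least $\pi$, the same argument shows that the $q$-periodic points form a compact subset of the open phase space. They are critical points of the $C^{15}$ function which assigns to $(\varphi_0,\varphi_1)$ the action of the closed polygonal line through the first $q$ points of its trajectory. Yomdin's theorem gives $(a)$.

In $(c)$ all steps are $O(1/q)$. A step of affine length $t$ is followed by one of length $t+O(t^4)$, and contributes $t^3/6+O(t^5)$ to the sum in (\ref{act1}); see \cite{BBN0}, or (\ref{Pi})--(\ref{Piexp}) below. The claim follows.

For $(d)$, let $\zeta_j$ be the integral of the $\pi$-periodic function $(\rho(u)\rho(u+\pi))^{1/3}$ over $[\varphi_j-\epsilon_j,\varphi_j]$. Then $\sum\zeta_j$ is a constant, and the $j$-th term of the sum in (\ref{act2}) is $\zeta_j^3/6+O(\zeta_j^4)$. Taking equal $\zeta_j$ gives one inequality. The other is Jensen's inequality for $\zeta^3/6-C\zeta^4$, which is convex for small $\zeta\ge0$.
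\end{proof}

\begin{definition}\label{def:nonres}
A table is non-resonant if neither $2A$ nor $4A$ is an integer multiple of $V$ or the action of a closed trajectory.
\end{definition}

\begin{lemma}\label{lem:nonres}
Non-resonant tables are residual in $\mathcal D^r$ and in $\mathcal{AS}^r$.
\end{lemma}
\begin{proof}
By (\ref{AV}), the first condition reads $V/A\notin\{1,4/3\}$, which is open. It is also dense: along $H+t\cos3\varphi$ (with $\varphi=0$ on the axis, in the symmetric case), $V-cA$ is a quadratic polynomial in $t$ with leading coefficient $4\pi(1+c)$.

Cover the polygons with $0<\delta_j<\pi$ by countably many compact boxes $I_0\times\dots\times I_{q-1}$ of such polygons, with $\sum|I_j|<1$. The tables having a closed trajectory of action $2A$ or $4A$ in a given box form a closed set. Take a smooth $\chi\ge0$, $\chi\not\equiv0$, which vanishes near every $I_j$ and is symmetric if the table is. Replacing $H$ by $H+t\chi$ increases $A$ strictly with $t$, and leaves unchanged the null set of actions of trajectories in the box. So this closed set has empty interior.
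\end{proof}

\begin{proposition}\label{prop:mark}
If $\mathcal A(\tilde\Omega)=\mathcal A(\Omega)$, then $\tilde A=A$ and $\tilde V=V$. If moreover $\Omega$ is non-resonant, then $\tilde\lambda=\lambda$ and, for $p\in\{1,2\}$,
$$\tilde M(p,q)\le M(p,q)\qquad\text{for all large }q,$$
with equality for all but $O(\sqrt Q)$ of the integers $q\le Q$.
\end{proposition}
\begin{proof}
Call $t$ \emph{thick} if the spectrum has dimension at least $1/3$ in every neighbourhood of $t$. By Lemma \ref{lem:long}, thick points lie in $\mathbb NV\cup2\mathbb NA$, and both $V$ and $2A$ are thick. By (\ref{AV}), $V$ is the smallest thick point and $2A$ is the next one. This proves the first claim.

Let $\Omega$ be non-resonant. In a small punctured neighbourhood of $2pA$, the spectrum consists of actions of $\Omega$ of type $(p,q)$ with $q$ large. It also consists of such actions of $\tilde\Omega$, together with a set $\Sigma$ of dimension at most $2/15$.

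Put $n=(\lambda/\tilde\lambda)^{3/2}$. The map $t\mapsto(\lambda^3/(12A-6t))^{1/2}$ sends the actions of type $(1,q)$ to $q+o(1)$ for $\Omega$, and to $nq+o(1)$ for $\tilde\Omega$. So $\dist(nq,\mathbb Z)\to0$, and $n$ is an integer. If $n\ge2$, then $\Sigma$ contains $M(1,q)$ for all large $q\notin n\mathbb Z$. These numbers form a set of dimension $1/3$, which is impossible. Thus $\tilde\lambda=\lambda$.

By Lemma \ref{lem:long}$(c)$, for large $q$ the number $\tilde M(p,q)$ is now an action of $\Omega$ of the same type. Hence $\tilde M(p,q)\le M(p,q)$. The reverse inequality follows in the same way unless $M(p,q)\in\Sigma$. But $\Sigma$ is covered by $O(\sqrt Q)$ intervals of length $Q^{-3}$, while the numbers $M(p,q)$ with large $q\le Q$ are $cQ^{-3}$-separated.
\end{proof}

\section{Normalization and deformations of the affine curvature}\label{S3}

Dilate the table so that its affine perimeter is $2\pi$, and let $\mathbb T=\mathbb R/2\pi\mathbb Z$. The affine arc-length parametrization $\gamma=(\gamma_1,\gamma_2):\mathbb T\to\mathbb R^2$ of the boundary satisfies
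$$\omega(\gamma',\gamma'')=1,\qquad\gamma'''=-k\gamma'.$$
We call $k$ the \emph{normalized curvature} of $\Omega$. It depends continuously, in $C^{r-3}$, on $\Omega\in\mathcal D^r$ and on the choice of the point $s=0$. Two tables are affine images of each other exactly when $\tilde k=k(\pm\,\cdot+t)$ for some $t$, the sign being that of the determinant. For a symmetric table we put $s=0$ on the axis, so that $k$ is even.

For an arbitrary continuous $k$ on $\mathbb T$, let $W_k(s,\cdot)$ solve $y''+ky=0$ with $y(s)=0$ and $y'(s)=1$. Then $W_k$ is antisymmetric. Set
$$P_k(s,t)=\int_s^tW_k(s,u)\,du,\qquad L_k(s,t)=\int_s^tP_k(v,t)\,dv,$$
so that $\partial_1L_k(s,t)=-P_k(s,t)$ and $\partial_2L_k(s,t)=P_k(t,s)$. For a table, $W_k(s,t)=\omega(\gamma'(s),\gamma'(t))$, and $L_k$ is the double integral in (\ref{act1}).

Write $W_k(s,s+tx)=xY(t)$. Then $Y''=-x^2k(s+tx)Y$ and $Y(t)=t+O(x^2)$. Therefore
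\begin{equation}\label{Pi}
P_k(s,s+x)=\frac{x^2}2+x^4\Pi_k(s,x),\qquad\Pi_k(s,x)=-\frac12\int_0^1(1-t)^2k(s+tx)Y(t)\,dt.
\end{equation}
If $k$ is bounded in $C^2$, it follows that
\begin{equation}\label{Piexp}
\Pi_k(s,x)=-\frac{k(s)}{24}-\frac{k'(s)}{60}x+O(x^2),\qquad L_k(s,s+x)=\frac{x^3}6+x^5\ell_k(s,x),
\end{equation}
with $\ell_k$ bounded in $C^2$ for $|x|\le1$. Variation of constants gives
\begin{equation}\label{duh}
W_k(v,u)-W_\kappa(v,u)=-\int_v^uW_k(v,z)\,(k-\kappa)(z)\,W_\kappa(z,u)\,dz.
\end{equation}
In particular, the derivative of $L$ at $\kappa$ in the direction $f$ is
\begin{equation}\label{lin}
L'_\kappa[f](s,t)=-\int_s^tf(z)P_\kappa(z,s)P_\kappa(z,t)\,dz.
\end{equation}

Call $(p,q)$ \emph{admissible} if $p=1$, or if $p=2$ and $q$ is odd, and write $h=2\pi p/q$. A \emph{configuration} is a sequence $\mathbf s$ with $s_{j+q}=s_j+2\pi p$ and $h/2\le s_{j+1}-s_j\le2h$. For real $k$ put
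$$\mathcal L_k(\mathbf s)=\sum_{j=0}^{q-1}L_k(s_j,s_{j+1}),\qquad\mu_k(p,q)=\min_{\mathbf s}\mathcal L_k(\mathbf s),\qquad\nu_k(p,q)=\min_{s_0=0}\mathcal L_k(\mathbf s).$$
These numbers are continuous in $k\in C^0$. By (\ref{act1}) and Lemma \ref{lem:long}$(c)$, for large $q$, locally uniformly in the table,
\begin{equation}\label{Mmu}
M(p,q)=2pA-\Big(\frac\lambda{2\pi}\Big)^3\mu_k(p,q).
\end{equation}

The next lemma says that the high Fourier modes of $k$ can be perturbed freely.

\begin{lemma}\label{lem:close}
Let $\Omega\in\mathcal D^r$ have normalized curvature $k$, and let $\mathcal V$ be the span of the functions $\gamma_i'\gamma_j'$ and $\gamma_i'\,\omega(\gamma,\gamma')$, for $i,j\in\{1,2\}$.
\begin{itemize}
\item[$(a)$] There are $d\in\mathbb N$ and a continuous map $f\mapsto e(f)$, from a neighbourhood of $0$ in $C^0(\mathbb T,\mathbb R)$ to the trigonometric polynomials of degree at most $d$, with $e(0)=0$, such that $k+f+e(f)$ is the normalized curvature of a table $\Omega_f$ with the same affine perimeter as $\Omega$. The map $f\mapsto\Omega_f$ is continuous from $C^{r-3}$ to $\mathcal D^r$ and sends $0$ to $\Omega$. If $\Omega$ is axially symmetric and $f$ is even, then $e(f)$ is even and $\Omega_f$ is axially symmetric.
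\item[$(b)$] If $k_N^1,k_N^2\to k$ are normalized curvatures and $(k^1_N-k^2_N)/t_N\to\delta$ for some $t_N>0$, all limits being uniform, then $\delta$ is $L^2$-orthogonal to $\mathcal V$.
\end{itemize}
\end{lemma}
\begin{proof}
Solve $\gamma_f'''=-(k+f)\gamma_f'$ with the initial data of $\gamma$. Then $\gamma_f(s+2\pi)=\mathcal C(f)\gamma_f(s)$, where $\mathcal C$ is a smooth map into the five-dimensional group of affine maps of determinant $1$. By variation of constants, $D\mathcal C(0)f$ is the affine vector field
$$z\mapsto-\int_0^{2\pi}f\;\omega(\gamma',z-\gamma)\,\gamma'\,ds.$$
So the kernel of $D\mathcal C(0)$ is $\mathcal V^\perp$, which proves $(b)$.

We claim that $\dim\mathcal V=5$. After division by $|\gamma'|^2$, a linear relation reads $B(T)+l(T)H=0$, where $T$ is the unit tangent, $B$ is quadratic and $l$ is linear. Subtracting the relations at $T$ and $-T$, we see that $l(T)$ times the width vanishes. Thus $l=0$ and $B=0$.

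Let $\mathcal V_d$ consist of the Fourier truncations at order $d$ of the elements of $\mathcal V$. For large $d$, the restriction of $D\mathcal C(0)$ to $\mathcal V_d$ is an isomorphism. The implicit function theorem gives a unique small $e(f)\in\mathcal V_d$ with $\mathcal C(f+e(f))=\mathrm{id}$. The resulting closed curve has positive curvature and turning number one. Undoing the dilation, we obtain $\Omega_f$. Its radius of curvature is a constant times the cube of the speed, so it varies continuously in $C^{r-1}$. In the symmetric case, both $\mathcal V_d$ and the closing condition are invariant under $s\mapsto-s$, so $e(f)$ is even by uniqueness.
\end{proof}

\section{An asymptotic formula in the affine parametrization}\label{S4}

Write $k=\sum\hat k_ne^{ins}$ and $|k|_\sigma=\sup_n(1+|n|)^\sigma|\hat k_n|$. For $\sigma>1$ one has $|k_1k_2|_\sigma\le C_\sigma|k_1|_\sigma|k_2|_\sigma$. Let $a_k$ be the primitive of $(k-\hat k_0)/30$ with zero mean. For an admissible pair $(p,q)$ define
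\begin{equation}\label{cG}
c_n=\hat k_n+h^2\,\widehat{(a_kk')}_n,\qquad G(\theta)=\sum_{l\neq0}\frac{c_{lq}}{l^4}\,e^{il\theta}.
\end{equation}
Note that $|a_kk'|_{\sigma-1}\le C|k|_\sigma^2$ for $\sigma>2$.

\begin{proposition}\label{prop:main}
Let $\sigma\ge23/2$ be a non-integer and let $R>0$. To each real $k$ with $|k|_\sigma\le R$ one can associate a polynomial $T_k$ of degree less than $\sigma+6$, with bounded coefficients depending continuously on $k$, so that the following hold for admissible $(p,q)$ with $q\ge q_0$. All constants, including $q_0$, depend only on $\sigma$ and $R$.
\begin{itemize}
\item[$(a)$] We have
$$\frac{\mu_k(p,q)}{12\pi p}=T_k(h)+q^{-4}\min_\theta G(\theta)+O(q^{-\sigma-6}).$$
\item[$(b)$] If $k$ is even, then $\nu_k(p,q)$ is attained at a unique configuration, which is a critical point of $\mathcal L_k$ in all variables, and
$$\frac{\nu_k(p,q)}{12\pi p}=T_k(h)+q^{-4}G(0)+q^{-\sigma-6}\varrho_k(p,q).$$
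On even functions, $\varrho_k(p,q)$ and the coefficients of $T_k$ are bounded and Lipschitz in $k$ for the norm $|\cdot|_\sigma$, uniformly in $(p,q)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $Q$ be large and $Q\le q\le4Q$. Put $\Lambda=Q^{3/4}$, $\Lambda_1=Q^{7/8}$ and $\varepsilon=\Lambda^{1-\sigma}$. Let $\kappa$ and $f$ be the parts of $k$ with frequencies $|n|\le\Lambda$ and $\Lambda<|n|\le Q^2$ respectively. Then
\begin{equation}\label{eps}
\|k-\kappa\|_{C^0}=O(\varepsilon),\qquad\|k-\kappa-f\|_{C^0}=O(\varepsilon^2),\qquad\varepsilon^2\le Q^{-\sigma-4}.
\end{equation}
We work in the Banach algebra $\mathcal B$ of functions on $\mathbb T$ with norm
$$\|g\|=\sum_n(1+|n|)^{\sigma-4}e^{|n|/\Lambda}|\hat g_n|.$$
We have $\|\kappa^{(i+j)}\|\le C\Lambda^j$ for $i\le2$ and all $j\ge0$. By Taylor's series, for $i\le2$ the maps $y\mapsto\kappa^{(i)}(\mathrm{id}+y)\in\mathcal B$ are bounded and holomorphic on $\|y\|\le4/\Lambda$. Solving the equation for $Y$ in $\mathcal B$, we see that the expansions (\ref{Pi}) and (\ref{Piexp}) for $\kappa$ hold in $\mathcal B$ whenever $s=\mathrm{id}+w$ and $\|w\|,\|x\|\le2/\Lambda$.

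In Steps 1--3 we allow $k$ to be complex, with $|k|_\sigma<2R$. All objects constructed there are holomorphic in $k$.

\medskip
\noindent\emph{Step 1: an almost invariant curve for $\kappa$.} For the moment let $h$ be any complex number with $|h|<1/\Lambda_1$. Let $\mathcal W$ be the space of trigonometric polynomials of zero mean and degree at most $\Lambda_1$, normed by $\|w''\|$. Let $\mathrm{pr}$ be the Fourier projection onto $\mathcal W$. The operator
$$\Delta_hw=h^{-2}\big(w(\cdot+h)-2w+w(\cdot-h)\big)$$
acts on $\mathcal W$ with multipliers $-n^2(1+O(|nh|^2))$, of modulus comparable to $n^2$.

For $w\in\mathcal W$ put $u=\mathrm{id}+w$, and write $u(\cdot\pm h)-u=\pm hy_\pm$. Then $y_\pm=1+O(\|w'\|)$. By (\ref{Pi}),
$$\mathcal E:=P_\kappa(u,u(\cdot+h))-P_\kappa(u,u(\cdot-h))=\tfrac12h^3(y_++y_-)\big(\Delta_hw-\mathcal N(w)\big),$$
where
$$\mathcal N(w)=-2h\,\frac{y_+^4\Pi_\kappa(u,hy_+)-y_-^4\Pi_\kappa(u,-hy_-)}{y_++y_-}.$$
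On the ball $\|w''\|\le2/\Lambda$, formula (\ref{Piexp}) gives
$$\mathcal N(w)=\frac{h^2}{30}\kappa'+O\big(|h|^3+|h|\,\|w'\|\big)=O(|h|/\Lambda).$$
By Cauchy's estimate, $\Delta_h^{-1}\mathrm{pr}\,\mathcal N$ is a contraction of the ball $\|w''\|\le1/\Lambda$. Let $w$ be its fixed point. It is holomorphic in $(k,h)$. By uniqueness, it is real when $k$ and $h$ are real, and odd when $k$ is even. The last display first gives $\|w''\|=O(|h|^2)$. Since $\Delta_ha_\kappa=\kappa'/30+O(|h|)$, it then gives
\begin{equation}\label{w}
\|(w-h^2a_\kappa)''\|=O(|h|^3).
\end{equation}

Now let $h=2\pi p/q$. The function $\Delta_hw-\mathcal N(w)$ is a constant plus frequencies $|n|>\Lambda_1$, and the latter part is uniformly $O(e^{-\Lambda_1/\Lambda})$. Moreover,
$$\int_{\mathbb T}\mathcal E\,u'\,d\theta=-\int_{\mathbb T}\frac d{d\theta}L_\kappa(u(\theta),u(\theta+h))\,d\theta=0,$$
and $(y_++y_-)u'=2+o(1)$. So the constant is equally small, and
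\begin{equation}\label{resid}
\|\mathcal E\|_{C^0}=O(Q^{-\infty}).
\end{equation}
For $\theta\in\mathbb R$, let $\mathbf u$ be the sequence $u_j=u(\theta+jh)$.

\medskip
\noindent\emph{Step 2: the action of $\mathbf u$ for $\kappa$.} The function $g=L_\kappa(u,u(\cdot+h))$ is $O(|h|^3)$ in $\mathcal B$. Since $p$ and $q$ are coprime, summing over the points $\theta+jh$ retains only the frequencies in $q\mathbb Z$. Thus $\mathcal L_\kappa(\mathbf u)=q\hat g_0+O(Q^{-\infty})$.

As a function of $h$, the quotient $\hat g_0/(6h)$ is bounded and holomorphic for $|h|<1/\Lambda_1$. Let $S_Q$ be its Taylor polynomial of degree $J=\lceil8(\sigma+6)\rceil$. At $h=2\pi p/q$ we have $h\Lambda_1=O(Q^{-1/8})$, so
\begin{equation}\label{step2}
\mathcal L_\kappa(\mathbf u)=12\pi p\,S_Q(h)+O(Q^{-\sigma-6}).
\end{equation}

\noindent\emph{Step 3: the term linear in $f$.} By (\ref{lin}),
$$\mathcal M:=\sum_{j=0}^{q-1}L'_\kappa[f](u_j,u_{j+1})=-qh^5\sum_{m\in q\mathbb Z}e^{im\theta}\int_0^1\widehat{(\Psi_t)}_m\,e^{imht}\,dt,$$
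where $\Psi_t=(f\circ u)K_t$ and, in $\mathcal B$,
$$K_t=h^{-4}u'\,P_\kappa\big(u,u(\cdot-th)\big)P_\kappa\big(u,u(\cdot+(1-t)h)\big)=\tfrac14t^2(1-t)^2+O(h^2).$$
We have $f(u(\phi))=\sum\hat f_ne^{in\phi}e^{inw(\phi)}$, and $\|nw\|=O(1)$ for $|n|\le Q^2$. So $e^{inw}K_t$ is bounded in $\mathcal B$. Since $\sigma\ge23/2$,
$$|\widehat{(\Psi_t)}_0|\le C\sum_{|n|>\Lambda}|n|^{-\sigma}|n|^{4-\sigma}=O(\Lambda^{5-2\sigma})=O(Q^{-\sigma-2}).$$
Next, (\ref{w}) gives
$$\Psi_t=\tfrac14t^2(1-t)^2\,(f+h^2a_\kappa f')+\sum_n\hat f_ne^{in\phi}X_{n,t},\qquad\|X_{n,t}\|=O(h^2+n^2h^4).$$
Consider the $m$-th Fourier coefficient of the last sum, for $|m|\ge q$. The terms with $|n|\ge|m|/2$ contribute $O(h^4|m|^{2-\sigma})$, and the others $O(e^{-|m|/(2\Lambda)})$. The total over $m\in q\mathbb Z\setminus\{0\}$ is $O(Q^{-\sigma-2})$.

At these frequencies we may replace $f+h^2a_\kappa f'$ by $k+h^2a_kk'$, with the same total error. Indeed, $\kappa+h^2a_\kappa\kappa'$ has degree at most $2\Lambda<q$, the modes of $k$ beyond $Q^2$ contribute $O(Q^{2-2\sigma})$, and $|(a_k-a_\kappa)k'|_{\sigma-1}=O(\Lambda^{-2})$. Finally,
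$$\int_0^1\tfrac14t^2(1-t)^2e^{imht}dt=-6(mh)^{-4}\qquad\text{when }mh\in2\pi\mathbb Z\setminus\{0\}.$$
We obtain
\begin{equation}\label{step3}
\mathcal M=12\pi p\,q^{-4}G(q\theta)+O(Q^{-\sigma-6}).
\end{equation}
By Cauchy's estimate, the errors in (\ref{step2}) and (\ref{step3}) also have Lipschitz constant $O(Q^{-\sigma-6})$ on $|k|_\sigma\le R$.

\medskip
\noindent\emph{Step 4: the true minimum.} Let $k$ be real. Write
$$\min_{s_0=u(\theta)}\mathcal L_k(\mathbf s)=\mathcal L_\kappa(\mathbf u)+\mathcal M+Z_1+Z_2,\qquad Z_1=\mathcal L_k(\mathbf u)-\mathcal L_\kappa(\mathbf u)-\mathcal M.$$
Apply (\ref{duh}) twice. Each of the $q$ terms of $Z_1$ becomes a sum of iterated integrals over $[u_j,u_{j+1}]$, containing either two factors $k-\kappa$ or one factor $k-\kappa-f$. Hence $Z_1=O(qh^5\varepsilon^2)$.

Let $\mathbf g$ be the gradient of $\mathcal L_k$ at $\mathbf u$ in the variables $s_1,\dots,s_{q-1}$. By (\ref{duh}) and (\ref{resid}), its entries are $O(h^4\varepsilon)$. So its Euclidean norm is $|\mathbf g|=O(q^{-7/2}\varepsilon)$.

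The configurations with given $s_0$ form a convex set. For a variation $\xi$ with $\xi_0=\xi_q=0$, put $\eta_j=\xi_{j+1}-\xi_j$, so that $|\xi|\le q|\eta|$. By (\ref{Piexp}), the Hessian of $\mathcal L_k$ on this set is at least
$$\tfrac h2|\eta|^2-C\big(h^3|\eta|^2+h^4|\xi||\eta|+h^5|\xi|^2\big)\ge cq^{-3}|\xi|^2.$$
Therefore the minimizer $\mathbf u+\xi$ is unique, and
$$|\xi|=O(q^3|\mathbf g|)=O(q^{-1/2}\varepsilon),\qquad|Z_2|\le|\mathbf g||\xi|=O(q^{-4}\varepsilon^2).$$
In particular, the minimizer is interior and non-degenerate. If $k$ is even and $\theta=0$, then $u(0)=0$ and the minimizer is invariant under $s_j\mapsto-s_{-j}$. It is then critical in $s_0$ as well.

Now differentiate with respect to $k$ in a real direction of unit $|\cdot|_\sigma$-norm, and denote the derivative by a dot. The bounds (\ref{eps}) hold for the derivatives. Cauchy's estimate gives $\dot u_j=O(h^2)$ and $\dot{\mathcal E}=O(Q^{-\infty})$. Differentiating the iterated integrals, endpoints included, we find $\dot Z_1=O(qh^5\varepsilon^2)$ and $|\dot{\mathbf g}|=O(q^{-7/2}\varepsilon)$.

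Since $\mathbf u+\xi$ is critical, we may keep $\xi$ fixed when differentiating $Z_2=\mathcal L_k(\mathbf u+\xi)-\mathcal L_k(\mathbf u)$. The Hessian along the segment from $\mathbf u$ to $\mathbf u+\xi$ is tridiagonal, and its entries have derivative $O(h^2)$. Thus
$$\dot Z_2=\dot{\mathbf g}\cdot\xi+O(h^2|\xi|^2)=O(q^{-3}\varepsilon^2).$$
By (\ref{eps}), both $Z_1+Z_2$ and its Lipschitz constant are $O(Q^{-\sigma-6})$. Minimizing over $\theta$, or taking $\theta=0$, we get the formulas in $(a)$ and $(b)$ for $Q\le q\le4Q$, with $S_Q$ in place of $T_k$.

\medskip
\noindent\emph{Step 5: a single polynomial.} Comparing the formulas for $Q$ and $2Q$, we see that $S_Q-S_{2Q}=O(Q^{-\sigma-6})$ at the points $2\pi/q$ with $2Q\le q\le4Q$. Interpolate at $J+1$ well separated such points. This shows that the coefficient of $h^j$ in $S_Q-S_{2Q}$ is $O(Q^{j-\sigma-6})$.

Let $Q$ run through the large powers of $2$. For $j<\sigma+6$, the $j$-th coefficient of $S_Q$ converges, uniformly in $k$, with error $O(Q^{j-\sigma-6})$. We take the limit as the $j$-th coefficient of $T_k$. For $j>\sigma+6$, the $j$-th coefficient of $S_Q$ is $O(Q^{j-\sigma-6})$. Hence $S_Q(h)-T_k(h)=O(Q^{-\sigma-6})$ for $h=O(1/Q)$. On even functions the same argument applies to the Lipschitz constants.
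\end{proof}

We call $D(p,q)=-\min G$ the \emph{depth}. The function $G+D$ is non-negative with mean $D$, and its first Fourier coefficient is $c_q$. From this and from (\ref{cG}),
\begin{equation}\label{depth}
|c_q|\le D(p,q),\qquad\big|D(p,q)-2|c_q|\big|\le\sum_{l\ge2}|c_{lq}|.
\end{equation}
For $|k|_\sigma\le R$ we also have
\begin{equation}\label{depth2}
c_q=\hat k_q+O(q^{-\sigma-1}),\qquad D(p,q)=O(q^{-\sigma}),\qquad D(2,q)-D(1,q)=O(q^{-\sigma-1}).
\end{equation}

\section{Proof of Theorem A}\label{S5}

Put $\sigma_0=23/2$. A tilde marks the objects attached to $\tilde k$.

\begin{definition}
A real function $\tilde k$ is an $m$-competitor of $k$ if
\begin{itemize}
\item[$(a)$] $|\tilde k|_{\sigma_0}\le m$;
\item[$(b)$] $\mu_{\tilde k}(1,q)\ge\mu_k(1,q)$ for all $q\ge m$;
\item[$(c)$] the set $E$ of those $q\ge m$ for which $\mu_{\tilde k}(p,q)\ne\mu_k(p,q)$ for some admissible $(p,q)$ has at most $m\sqrt Q$ elements in $[1,Q]$, for every $Q$.
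\end{itemize}
\end{definition}

Let $\dist(k,\tilde k)$ be the minimum of $\|\tilde k-k(\pm\,\cdot+t)-c\|_{C^0}$ over the sign and over $t,c\in\mathbb R$. For $m\ge5$, let $\mathcal F_m\subset\mathcal X$ be the set of tables whose normalized curvature $k$ has an $m$-competitor with $\dist(k,\tilde k)\ge1/m$. The ball $|\tilde k|_{\sigma_0}\le m$ is compact in $C^0$, and conditions $(b)$ and $(c)$ pass to uniform limits. So $\mathcal F_m$ is closed. We shall prove that it has empty interior.

The first step is that a competitor is as smooth as $k$.

\begin{lemma}\label{lem:reg}
Let $\sigma\in\sigma_0+\mathbb N$, let $k\in C^\infty$ satisfy $|k|_\sigma\le R$, and let $\tilde k$ be an $m$-competitor of $k$. There is $C=C(\sigma,R,m)$ such that $|\tilde k|_\sigma\le C$ and, for admissible pairs with $q\ge C$,
\begin{align*}
\tilde D(1,q)&\le D(1,q)+Cq^{-\sigma-2},\\
|\tilde D(p,q)-D(p,q)|&\le Cq^{-\sigma-2}\qquad\text{if }q\notin E.
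\end{align*}
\end{lemma}
\begin{proof}
Suppose that $|\tilde k|_\alpha$ and $|k|_{\alpha+1}$ are bounded, for some $\alpha\in\{\sigma_0,\sigma_0+1,\dots\}$. Apply Proposition \ref{prop:main} with exponent $\alpha$, and let $\Theta=T_{\tilde k}-T_k$. For large $q\notin E$,
\begin{equation}\label{Theta}
\Theta(2\pi p/q)=q^{-4}\big(\tilde D(p,q)-D(p,q)\big)+O(q^{-\alpha-6}).
\end{equation}
By (\ref{depth2}), $\Theta(0)=0$ and $\Theta(4\pi/q)-\Theta(2\pi/q)=O(q^{-\alpha-5})$ for infinitely many odd $q$. So $\Theta$ has no terms of degree less than $\alpha+5$. Its coefficients are bounded, so condition $(b)$ gives, for all large $q$,
$$|\hat{\tilde k}_q|\le\tilde D(1,q)+O(q^{-\alpha-1})\le D(1,q)+O(q^{-\alpha-1})=O(q^{-\alpha-1}).$$
Thus $|\tilde k|_{\alpha+1}$ is bounded. By induction, $|\tilde k|_\sigma\le C$, and also $\tilde k\in C^\infty$.

Both depths therefore decay faster than any power of $q$. Then (\ref{Theta}) with $\alpha=\sigma$ forces $\Theta=0$, and the two inequalities follow from Proposition \ref{prop:main}$(a)$.
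\end{proof}

\begin{proposition}\label{prop:probe}
Let $\Omega$ be a $C^\infty$ table in the interior of $\mathcal F_m$, with normalized curvature $k$. Then there is a real $\tilde k$ with $|\tilde k|_{\sigma_0}\le m$ and $\dist(k,\tilde k)\ge1/m$ such that
\begin{equation}\label{bisp}
|\hat{\tilde k}_j|=|\hat k_j|,\qquad\re\big(\hat{\tilde k}_j\hat{\tilde k}_l\hat{\tilde k}_{-j-l}\big)=\re\big(\hat k_j\hat k_l\hat k_{-j-l}\big)
\end{equation}
whenever $j$, $l$ and $j+l$ are non-zero.
\end{proposition}
\begin{proof}
By compactness, it is enough to satisfy any finite number of the identities (\ref{bisp}). Put $b_j=2\pi^2\hat k_j/(15j)$ for $j\neq0$, and $b_0=0$. With this notation, (\ref{cG}) reads
\begin{equation}\label{conv}
c_n=\hat k_n+\frac{p^2}{q^2}\sum_jb_j\,(n-j)\,\hat k_{n-j}.
\end{equation}
Hence, for any function in a bounded set of $|\cdot|_\sigma$ and for $n\ge q$,
\begin{equation}\label{local}
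|c_n-\hat k_n|\le Cq^{-2}\Big(n\max_{|j|\le n/100}|\hat k_{n-j}|+n^{-\sigma-1}\Big).
\end{equation}

\noindent\emph{Step 1: the perturbation.} A \emph{pattern} is a finitely supported sequence $g:\mathbb Z\to\mathbb C$ with $g_0=0$. Fix a finite list of patterns, all real if $\mathcal X=\mathcal{AS}^r$. For large $N$, take a maximal arithmetic progression of odd integers $n\in[N,1.1N]$ with difference $2\lfloor N^{1/4}\rfloor$. Assign the patterns cyclically to its terms, calling $g^n$ the pattern of $n$, and set
$$f_N(s)=2\re\sum_nn^{-\sigma}\Big(\sum_jg_j^ne^{i(n+j)s}-\frac{(b*g^n)_0}n\,e^{ins}\Big).$$
Then $|f_N|_\sigma=O(1)$, and $f_N\to0$ in $C^j$ for $j<\sigma-1$. In the symmetric case $f_N$ is even. Fix $\sigma\in\sigma_0+\mathbb N$ so large that the table $\Omega_{f_N}$ of Lemma \ref{lem:close} belongs to $\mathcal F_m$ for large $N$. This is possible also for $r=\infty$, since a basic neighbourhood involves finitely many derivatives.

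So $k_N=k+f_N+e(f_N)$ has an $m$-competitor $\tilde k_N$ with $\dist(k_N,\tilde k_N)\ge1/m$ and exceptional set $E_N$. By Lemma \ref{lem:reg}, $|\tilde k_N|_\sigma$ is bounded. Along a subsequence, $\tilde k_N$ converges uniformly to some $\tilde k$ with $|\tilde k|_{\sigma_0}\le m$ and $\dist(k,\tilde k)\ge1/m$. In the rest of the proof, $c,D$ refer to $k_N$ and $\tilde c,\tilde D$ to $\tilde k_N$, while $b,\tilde b$ refer to the limits $k,\tilde k$.

\medskip
\noindent\emph{Step 2: higher harmonics are negligible.} Beyond the frequency $1.15N$, the Fourier coefficients of $k_N$ are those of the smooth function $k$. By (\ref{local}), $c_n=O(q^{-2}n^{-\sigma})$ for $n\ge\max(q,1.2N)$. Hence $D(1,q)=O(q^{-\sigma-2})$ for $q\ge1.2N$. By Lemma \ref{lem:reg} and (\ref{depth}), $\tilde c_q=O(q^{-\sigma-2})$ for $p=1$ and these $q$.

By (\ref{depth2}), the $n$-th coefficient of $\tilde k_N$ is then $O(n^{-\sigma-1})$ for $n\ge1.2N$. By (\ref{local}) with $q=n$, it is $O(n^{-\sigma-2})$ for $n\ge1.3N$. Using (\ref{local}) once more, $\tilde c_n=O(q^{-2}n^{-\sigma})$ for $n\ge\max(q,1.3N)$. Now (\ref{depth}) and Lemma \ref{lem:reg} give
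\begin{equation}\label{moduli}
|\tilde c_q|=|c_q|+O(N^{-\sigma-2})\qquad\text{for admissible }(p,q)\text{ with }q\in[0.9N,1.2N]\setminus E_N.
\end{equation}

\noindent\emph{Step 3: comparing $p=1$ with $p=2$.} Fix a pattern $g$ of the list. It is assigned to at least $cN^{3/4}$ integers, while $E_N$ has $O(N^{1/2})$ elements below $2N$. So one of these integers, $n=n(N)$, is at distance at least $\lfloor N^{1/4}\rfloor$ from $E_N$. For every $j$ we have $n^\sigma\widehat{(k_N)}_{n+j}\to g_j$. Along a further subsequence, $n^\sigma\widehat{(\tilde k_N)}_{n+j}$ converges for every $j$, say to $\tilde g_j$.

Fix $j$ and let $q=n+j$. By dominated convergence in (\ref{conv}),
$$n^\sigma c_q=n^\sigma\widehat{(k_N)}_q+\frac{p^2}n\big((b*g)_j+o(1)\big),$$
and likewise with tildes. Let $z$ and $\tilde z$ be the values of $n^\sigma c_q$ and $n^\sigma\tilde c_q$ for $p=1$. Then $z\to g_j$ and $\tilde z\to\tilde g_j$, and (\ref{moduli}) gives $|\tilde z|=|z|+O(n^{-2})$. Thus
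\begin{equation}\label{id1}
|\tilde g_j|=|g_j|\qquad\text{for all }j.
\end{equation}
If $j$ is even, then $q$ is odd, and (\ref{moduli}) with $p=2$ gives
$$\Big|\tilde z+\frac3n(\tilde b*\tilde g)_j\Big|=\Big|z+\frac3n(b*g)_j\Big|+o(1/n).$$
Squaring and comparing with the case $p=1$, we find
\begin{equation}\label{id2}
\re\big(\overline{\tilde g_j}\,(\tilde b*\tilde g)_j\big)=\re\big(\overline{g_j}\,(b*g)_j\big)\qquad\text{for even }j.
\end{equation}
For $j=0$, the last term in $f_N$ was chosen so that $z=o(1/n)$. Then $\tilde z=o(1/n)$ too, and
\begin{equation}\label{id3}
|(\tilde b*\tilde g)_0|=|(b*g)_0|.
\end{equation}

\noindent\emph{Step 4: choice of the patterns.} Let $\mathbf 1_j$ be the indicator of $\{j\}$. For $g=\mathbf 1_{-j}$, identities (\ref{id1}) and (\ref{id3}) give $|\tilde b_j|=|b_j|$. This is the first identity in (\ref{bisp}).

The second identity is symmetric in $j$, $l$ and $-j-l$, so we may assume that $j$ is even. Put in the list $\mathbf 1_{-j}$, $\mathbf 1_{-l}$, $\mathbf 1_{-j-l}$ and
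$$g=\mathbf 1_{-j}+\overline{b_l}\,\mathbf 1_{-j-l},$$
which is real when $k$ is even. By (\ref{id1}), $\tilde g=\zeta(\mathbf 1_{-j}+\eta\mathbf 1_{-j-l})$ with $|\zeta|=1$ and $|\eta|=|b_l|=|\tilde b_l|$. Identity (\ref{id2}) at $-j$ says that $\re(\eta\tilde b_l)=|b_l|^2$. This forces $\eta=\overline{\tilde b_l}$. Now (\ref{id3}) reads
$$\big|\tilde b_j+\overline{\tilde b_l}\,\tilde b_{j+l}\big|=\big|b_j+\overline{b_l}\,b_{j+l}\big|.$$
Squaring gives the second identity in (\ref{bisp}).
\end{proof}

\begin{lemma}\label{lem:phase}
Let $k$ be real and continuous, with $\hat k_j=|\hat k_j|e^{i\phi_j}\neq0$ for all $j>d$. Assume either that $k$ is even, or that $\pi$ and the $\phi_j$, $j>d$, are linearly independent over $\mathbb Q$. If a real continuous $\tilde k$ satisfies (\ref{bisp}), then $\dist(k,\tilde k)=0$.
\end{lemma}
\begin{proof}
For $j,l>d$ let $B(j,l)=\phi_j+\phi_l-\phi_{j+l}$. By (\ref{bisp}), $\tilde B(j,l)\equiv\epsilon_{j,l}B(j,l)$ modulo $2\pi$, with $\epsilon_{j,l}=\epsilon_{l,j}=\pm1$. If $k$ is even, we may take all signs equal to $1$. Otherwise, insert these relations in the identity
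$$\tilde B(j,l)+\tilde B(j+l,n)=\tilde B(l,n)+\tilde B(j,l+n)$$
and compare the coefficients of $\phi_l$. This gives $\epsilon_{j,l}=\epsilon_{l,n}$ for $j,n\ne l$. So the sign is the same for all pairs $j\ne l$. Replacing $\tilde k(s)$ by $\tilde k(-s)$ if necessary, we may assume that it is $1$.

Then $\psi_j=\tilde\phi_j-\phi_j$ satisfies $\psi_{j+l}\equiv\psi_j+\psi_l$ for $j\ne l$. In particular, $\psi_{j+1}-\psi_j\equiv\psi_{l+1}-\psi_l$ for $l>j+1$, and so $\psi_j\equiv jt$ for some $t$. After a translation, $\hat{\tilde k}_j=\hat k_j$ for all $j>d$.

For $1\le l\le d$ we now have $\re\big((\hat{\tilde k}_l-\hat k_l)\hat k_j\hat k_{-j-l}\big)=0$ for all $j>d$. In the independent case the numbers $\hat k_j\hat k_{-j-l}$ span $\mathbb C$ over $\mathbb R$. In the even case we get $\re\hat{\tilde k}_l=\hat k_l$, and the moduli agree. In both cases $\hat{\tilde k}_l=\hat k_l$.
\end{proof}

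\begin{proof}[Proof of Theorem A]
Suppose that $\mathcal F_m$ has non-empty interior. The interior contains a $C^\infty$ table. Apply Lemma \ref{lem:close} with a $C^\infty$-small $f$, choosing its Fourier coefficients one after the other. We obtain a $C^\infty$ table in the interior whose curvature satisfies the hypothesis of Lemma \ref{lem:phase}. That lemma then contradicts Proposition \ref{prop:probe}. So each $\mathcal F_m$ is nowhere dense. By Lemma \ref{lem:nonres}, the set $\mathcal G$ of non-resonant tables outside $\bigcup_m\mathcal F_m$ is residual.

Let $\Omega\in\mathcal G$, and let $\tilde\Omega$ satisfy $(a)$ or $(b)$. Use Proposition \ref{prop:mark} in the first case and Lemma \ref{lem:long}$(c)$ in the second. The two tables have the same area and affine perimeter and, by (\ref{Mmu}), $\tilde k\in C^{12}$ is an $m$-competitor of $k$ for all large $m$. Hence $\dist(k,\tilde k)=0$, that is, $\tilde k=k(\pm\,\cdot+t)+c$.

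For a normalized curvature, a non-zero solution of $y''+ky=0$ is a component of $\gamma'$. If it vanishes at $0$, its second positive zero is therefore $2\pi$. By Sturm's comparison theorem, $c=0$. So the tables are equivalent.

Finally, consider a continuous area-isospectral family through $\Omega$. The parameters for which the sign $+$ occurs, and those for which the sign $-$ occurs, form two closed sets covering $[-1,1]$. If they are disjoint, the second is empty. If they meet, $k$ has a reflection symmetry and the two sets coincide. In both cases the family is equi-affine.
\end{proof}

\section{Proof of Theorem B}\label{S6}

A continuous family in $\mathcal{AS}^r$, with a chosen endpoint of its axis, gives a continuous family $k_\tau$ of even normalized curvatures. Call an even normalized curvature \emph{stable} if it has a $C^{r-3}$-neighbourhood in which every such family coming from an area-isospectral one is constant. Let $\mathcal O$ be the set of tables in $\mathcal{AS}^r$ all of whose axes have an endpoint giving a stable curvature.

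Stability is an open condition, and a limit of axes is an axis. So $\mathcal O$ is open. For an area-isospectral family with $k_0$ stable, the set $\{\tau:k_\tau=k_0\}$ is open and closed, and the area is constant by Proposition \ref{prop:mark}. Thus the family is equi-affine.

It remains to show that $\mathcal O$ contains the ellipses, and that every $C^\infty$ symmetric table is a limit of $C^\infty$ tables in $\mathcal O$. For a smooth curvature, stability for one $r$ implies stability for all larger $r$. We may therefore assume that $r$ is finite. Put $\sigma=r-13/4$, so that the $C^{r-3}$ norm controls $|\cdot|_\sigma$.

\subsection{A compactness argument}
Consider an area-isospectral family with $|k_\tau|_\sigma\le R$. By Proposition \ref{prop:main}$(b)$, for $q\ge q_0$ the number $2pA-(\lambda_\tau/2\pi)^3\nu_{k_\tau}(p,q)$ is the action of a closed trajectory. It is continuous in $\tau$ and lies in a fixed null set, so it is constant. By Lemma \ref{lem:long}$(c)$, $\lambda_\tau$ is constant. Hence so is $\nu_{k_\tau}(p,q)$.

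Let $k$ be a smooth even normalized curvature. Suppose that $k_N^1\ne k_N^2$ are even normalized curvatures which tend to $k$ in $|\cdot|_\sigma$ and have the same $\nu(p,q)$ for $q\ge q_0$. Put
$$t_N=|k_N^1-k_N^2|_\sigma,\qquad\delta_N=\frac{k_N^1-k_N^2}{t_N},\qquad\Theta_N=\frac{T_{k^1_N}-T_{k^2_N}}{t_N},\qquad v_N=a_{\delta_N}(k_N^1)'+a_{k_N^2}\delta_N'.$$
By Proposition \ref{prop:main}$(b)$, the coefficients of $\Theta_N$ are bounded and, uniformly in $N$,
\begin{equation}\label{diff}
q^4\Theta_N(h)+2\sum_{l\ge1}l^{-4}\Big(\widehat{(\delta_N)}_{lq}+h^2\widehat{(v_N)}_{lq}\Big)=O(q^{-\sigma-2}).
\end{equation}
Here $|v_N|_{\sigma-1}=O(1)$. Compare $p=1$ and $p=2$ as in Lemma \ref{lem:reg}. We find that $\Theta_N$ has no terms of degree less than $\sigma+5$. Therefore
\begin{equation}\label{mono}
\Theta_N(h)=C_Nh^{\sigma+21/4},\qquad C_N=O(1).
\end{equation}
Then (\ref{diff}) gives $\sum_{l\ge1}l^{-4}\widehat{(\delta_N)}_{lq}=O(q^{-\sigma-1})$ for $q\ge q_0$. By M\"obius inversion, $|\delta_N|_{\sigma+1}=O(1)$. So a subsequence of $\delta_N$ converges in $|\cdot|_\sigma$ to an even function $\delta$ with $|\delta|_\sigma=1$. By Lemma \ref{lem:close}$(b)$, $\delta\perp\mathcal V$. In each of the next two subsections we reach a contradiction by showing that $\delta=0$.

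\subsection{Ellipses}
Here $k\equiv1$ and $L_1(s,s+x)=x-\sin x$. For $p=1$ and every $q\ge3$, the sequence $s_j=jh$ is a non-degenerate critical point of $\mathcal L_1$ among those with $s_0=0$. For even curvatures near $1$ it continues to a unique nearby critical point, which is symmetric and hence a closed trajectory. The critical value is a $C^1$ function of the curvature. For $q\ge q_0$ it equals $\nu(1,q)$. For the finitely many $q<q_0$ it is constant along area-isospectral families near $1$, by the argument above.

If $k\equiv1$ is not stable, we therefore obtain $\delta$ as above, with $\sum_{j=0}^{q-1}L_1'[\delta](jh,(j+1)h)=0$ for all $q\ge3$. The condition $\delta\perp\mathcal V$ means that $\hat\delta_n=0$ for $|n|\le2$. Since $P_1(z,s)=1-\cos(z-s)$, formula (\ref{lin}) gives
$$0=\sum_{j=0}^{q-1}L_1'[\delta](jh,(j+1)h)=12q\sin h\sum_{l\ge1}\frac{\hat\delta_{lq}}{(l^2q^2-1)(l^2q^2-4)}\qquad\text{for all }q\ge3.$$
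By M\"obius inversion $\delta=0$, a contradiction. So the ellipses belong to $\mathcal O$.

\subsection{Density}
Let $\Omega$ be a $C^\infty$ symmetric table with normalized curvature $k$. For odd $N$ put
$$f_N=2N^{-\sigma-1/2}\big(\cos Ns+\cos(N+1)s\big),\qquad k_N=k+f_N+e(f_N).$$
Since $\|f_N\|_{C^{r-3}}=O(N^{-1/4})$, we have $\Omega_{f_N}\to\Omega$. For large $N$, two consecutive Fourier coefficients of $k_N$ are non-zero. So $\Omega_{f_N}$ has no rotational symmetry, and it has only one axis. We claim that $k_N$ is stable for large $N$.

If not, then for infinitely many $N$ there are $k_N^1,k_N^2$ as above with $|k_N^i-k_N|_\sigma\le1/N$. Since $|\delta_N|_{\sigma+1}=O(1)$, for $n\ge N/2$ we have
$$\widehat{(v_N)}_n=\widehat{(a_{\delta_N}f_N')}_n+O(n^{1-\sigma}/N).$$
Put $\alpha_j=\hat\delta_j/j$ for $j\neq0$, and $\alpha_0=0$. For a fixed even $j$ and $q=N+j$, it follows that
$$N^{\sigma-1/2}\sum_{l\ge1}l^{-4}\widehat{(v_N)}_{lq}\longrightarrow\frac{\alpha_j+\alpha_{j-1}}{30}.$$
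Subtract (\ref{diff}) for $p=1$ from (\ref{diff}) for $p=2$, and multiply by $q^2N^{\sigma-1/2}$. By (\ref{mono}) we get
$$C_N'N^{1/4}+\frac{4\pi^2}5(\alpha_j+\alpha_{j-1})=o(1),$$
where $C_N'$ does not depend on $j$. So $\alpha_j+\alpha_{j-1}$ is the same for all even $j$. It tends to $0$ as $j\to\infty$, hence it vanishes. Since $\alpha_{-j}=-\alpha_j$, it vanishes for odd $j$ too. As $\alpha_0=0$, all $\alpha_j$ are zero and $\delta$ is constant. But $\delta\perp(\gamma_1')^2$, so $\delta=0$. This contradiction proves the claim, and Theorem B. \qed

\section{Proof of Theorem C}\label{S7}

In the given open set, choose a $C^\infty$ table whose curvature $k$ satisfies the independence hypothesis of Lemma \ref{lem:phase}. Let $d$ be large enough for that lemma and for Lemma \ref{lem:close}. Fix $\sigma\in\sigma_0+\mathbb N$ with $\sigma>r$, a large integer $Q$, and $Q'>Q$. For $t=(t_n)_{Q\le n\le Q'}$ and $y=(y_n)_{Q\le n\le3Q}$ with entries in $[-1,1]$, extended by zero, put
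$$f_{t,y}=2\re\sum_{n\ge Q}n^{-\sigma}(2+t_n+iy_n)e^{ins}.$$
If $Q$ is large, all the tables $\Omega_{f_{t,y}}$ lie in the open set. Their curvatures are bounded in $|\cdot|_\sigma$, independently of $Q$ and $Q'$.

To $(t,y)$ we associate the area, the coefficients of degree less than $\sigma+4$ of the polynomial of Proposition \ref{prop:main}, and the numbers $M(1,q)$ for $3\le q\le Q'$. These are fewer than $Q'+\sigma+5$ continuous functions on a cube of dimension $Q'+Q+2$. By the Borsuk--Ulam theorem, they agree at two antipodal boundary points $\pm(t,y)$.

By (\ref{Mmu}) and Proposition \ref{prop:main}$(a)$, the depths $D(1,q)$ of the two tables differ by $O(q^{-\sigma-1/2})$ for $Q\le q\le Q'$. If $|t_q|=1$, one of the numbers $|2\pm(t_q+iy_q)|$ is at least $3$ and the other is at most $\sqrt2$. By (\ref{depth}) the depths then differ by at least $q^{-\sigma}$, which is impossible for large $Q$. Therefore $\max_n|y_n|=1$.

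Let $Q'\to\infty$ along a subsequence for which all the coordinates converge. We obtain two tables in the open set with the same marked area spectrum. Their curvatures $k^+$ and $k^-$ are different, because $y\ne0$, and both have the Fourier coefficients of $k$ for $d<n<Q$. Suppose that $k^-=k^+(\pm\,\cdot+s_0)$. The sign $-$ would give a rational relation between $\pi$, $\phi_{d+1}$ and $\phi_{d+2}$. The sign $+$ would give $s_0\in2\pi\mathbb Z$, and so $k^+=k^-$. Hence the two tables are not affine images of each other. \qed

\end{document}
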